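# Monotonicity on hypergrids: estimating the distance with exp(Õ(d^{1/4})) queries, and testing with Õ(√d)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the distance of a function $f:[n]^d\to\{0,1\}$ to monotonicity can be estimated to any constant additive error with $\exp(O(d^{1/4}\log d))$ non-adaptive queries, for every $n$. The best previous bound, even on the hypercube, was $\exp(\tilde O(\sqrt d))$, obtained by learning. Our bound matches the non-adaptive lower bound of Chen, De, Li, Nadimpalli and Servedio up to the logarithm in the exponent. We obtain equally tight bounds for tolerant unateness testing and for testing intersecting families.

We also give a one-sided non-adaptive monotonicity tester that makes $\tilde O(\sqrt d/\varepsilon^2)$ queries on every hypergrid. This removes the $d^{o(1)}$ loss in the tester of Black, Chakrabarty and Seshadhri. The proofs are self-contained.

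## 1. Introduction

Order $[n]^d$ coordinatewise and give it the uniform measure. For Boolean $f$, let $\varepsilon_f$ be the minimum of $\Pr[f\ne g]$ over monotone Boolean $g$.

An *$(\varepsilon_1,\varepsilon_2)$-tolerant tester* accepts if $\varepsilon_f\le\varepsilon_1$ and rejects if $\varepsilon_f\ge\varepsilon_2$, each with probability at least $2/3$. An *$\varepsilon$-tester* is the case $(0,\varepsilon)$. It is *one-sided* if it never rejects a monotone function. An algorithm is *non-adaptive* if it chooses all its queries before seeing any answer. All our bounds count queries.

### 1.1 Previous results

**Testing.** Dodis et al. [DGL+99] tested monotonicity on $[n]^d$ with $\tilde O(d/\varepsilon)$ queries. On the hypercube, Khot, Minzer and Safra [KMS18] achieved $\tilde O(\sqrt d/\varepsilon^2)$.

Black, Chakrabarty and Seshadhri [BCS18] gave the first hypergrid tester sublinear in $d$, with $\tilde O(d^{5/6})\,\mathrm{poly}(\log n,1/\varepsilon)$ queries, and later removed the dependence on $n$ [BCS20]. The bounds $\tilde O(n^3\sqrt d/\varepsilon^2)$ [BKKM23] and $\tilde O(n\sqrt d/\varepsilon^2)$ [BCS23a] followed. The best bound for general $n$ is $\varepsilon^{-2}d^{1/2+O(1/\log\log d)}$ [BCS23b].

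Non-adaptive testers need $\tilde\Omega(\sqrt d)$ queries [CWX17]. For every $c>0$, adaptive testers need $\Omega(d^{1/2-c})$ queries when $\varepsilon$ is a small enough constant [CCC+25].

**Tolerant testing.** For a constant gap $\varepsilon_2-\varepsilon_1$, the best upper bound is $\exp(\tilde O(\sqrt d))$. It comes from agnostic learning [BT96, KKMS08, HY22]. With $\mathrm{poly}(d,1/\varepsilon_f)$ queries on the hypercube, an $\tilde O(\sqrt d)$-factor approximation is known [PRW22].

Building on [PRW22], Chen, De, Li, Nadimpalli and Servedio [CDL+24a] proved the following lower bound. For every $\varepsilon\in[1/\sqrt d,1)$ there are $\varepsilon_1=\Theta(\varepsilon)$ and $\varepsilon_2=\varepsilon_1+\Theta(\varepsilon)$ such that non-adaptive $(\varepsilon_1,\varepsilon_2)$-tolerant testing of monotonicity, or of unateness, on $\{0,1\}^d$ needs
$$\exp\big(\Omega(d^{1/4}/\sqrt\varepsilon)\big)\tag{1}$$
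queries. They asked where the truth lies between $2^{d^{1/4}}$ and $2^{\sqrt d}$.

### 1.2 New results

**Theorem 1.** For all $n,d$ and $\theta,\eta\in(0,1]$, there is a non-adaptive algorithm that makes
$$\exp\left(O\left(\frac{d^{1/4}}{\sqrt{\theta\eta}}\,\log\frac{2d}{\theta\eta}\right)\right)\tag{2}$$
queries to $f:[n]^d\to\{0,1\}$ and, with probability at least $2/3$, outputs a number in $[(1-\theta)\varepsilon_f-\eta,\ \varepsilon_f+\eta]$.

Taking $\eta=(\varepsilon_2-\varepsilon_1)/4$ and $\theta=\eta/\varepsilon_2$ gives an $(\varepsilon_1,\varepsilon_2)$-tolerant tester with
$$\exp\left(O\left(\frac{d^{1/4}\sqrt{\varepsilon_2}}{\varepsilon_2-\varepsilon_1}\,\log\frac{2d}{\varepsilon_2-\varepsilon_1}\right)\right)$$
queries. For the parameters of (1) this is $\exp(O(d^{1/4}\varepsilon^{-1/2}\log d))$. So (1) is tight in both $d$ and $\varepsilon$, throughout its range, up to a factor $\log d$ in the exponent. In particular, estimating the distance is far cheaper than learning monotone functions, which takes $2^{\Omega(\sqrt d)}$ queries (see [BCO+15]).

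The method applies to three other properties.

- A function is *unate* if it becomes monotone after reversing some coordinates.
- A function on $\{0,1\}^d$ is *intersecting* if any two points of $f^{-1}(1)$, possibly equal, share a coordinate equal to $1$.
- A function is *$k$-monotone* if no chain of $k+1$ points has values $1,0,1,0,\dots$.

**Theorem 2.** There are non-adaptive algorithms for the following tasks.

1. Estimating the distance to unateness on $[n]^d$, with the guarantee and query bound of Theorem 1.
2. $\varepsilon$-testing whether a function on $\{0,1\}^d$ is intersecting, with $\exp(O(d^{1/4}\varepsilon^{-1/2}\log(2d/\varepsilon)))$ queries.
3. Estimating the distance to $k$-monotonicity on $[n]^d$ within $\pm\eta$, with $\exp(O(kd^{1/4}\eta^{-1}\log(2dk/\eta)))$ queries.

For constant parameters, and $k\ge2$ in part 3, the previous upper bound in each case was $\exp(\tilde O(\sqrt d))$ [CDL+24a, CDL+24b, CGG+19, HY22]. Up to the logarithm in the exponent, part 1 matches (1), and part 2 matches the non-adaptive lower bound $\exp(\Omega(d^{1/4}/\sqrt\varepsilon))$ of [CDL+24b]. Two-sided error is necessary in parts 2 and 3, since one-sided non-adaptive testers need $2^{\Omega(\sqrt d)}$ queries [CDL+24b, GKW19].

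Our last result concerns the problem of [BCS18] itself.

**Theorem 3.** For all $n,d$ and $\varepsilon\in(0,1)$, monotonicity of $f:[n]^d\to\{0,1\}$ has a one-sided non-adaptive $\varepsilon$-tester with $O\big(\varepsilon^{-2}\sqrt d\,\log^{9/2}(2d/\varepsilon)\big)$ queries.

The dependence on $d$ is optimal for non-adaptive testers up to logarithmic factors. The proof uses no directed Talagrand inequality, so it is also a new proof of the upper bound of [KMS18].

We do not determine the adaptive complexity of tolerant testing, or whether the logarithm in (2) is needed.

### 1.3 Ideas and credit

The distance to monotonicity is the value of a linear program whose variables are a function $g$ and its discrete gradient $\nabla g$. Theorem 1 rests on three observations.

- A monotone Boolean function has total influence $O(\sqrt d)$. So the program has an optimal solution of Euclidean norm $O(d^{1/4})$.
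- A dimension-free directed Poincaré inequality shows that nearly feasible solutions can be repaired cheaply. So a splitting method finds the value, to constant accuracy, in $O(d^{1/4})$ iterations.
- Each iteration is a coordinatewise map followed by a linear isometry, and the isometry can be replaced by a random matrix with $\mathrm{poly}(d)$ entries per row. So one entry of the final iterate depends on only $d^{O(d^{1/4})}$ values of $f$.

For Theorem 3, we average $f$ along a random upward path and apply the same Poincaré inequality to the average. We then show that the negative gradient of the average at a point forces violations on the paths from that point.

Several ingredients come from earlier work. Our graph is a weighted version of the augmented hypergrid of [CS13, BCS18]. Directed $L^2$ Poincaré inequalities were proved by Ferreira Pinto [Fer24] for the solid cube and by Fei and Ferreira Pinto [FF25] for the hypercube; our tensorization step adapts their dynamical argument. Domain reduction is due to [BCS20], and our version uses the diagonal argument of [HY22]. The iteration is Peaceman–Rachford splitting [LM79], with a standard averaged-iterate analysis (see [DY16]). Simulating a few rounds of a local process by queries goes back to [PR07].

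## 2. Three lemmas

For real functions on $[n]^d$, write $\langle g,h\rangle=\mathbb E[gh]$, and let $\|\cdot\|$ and $\operatorname{dist}$ be the associated norm and distance. Put $t_+=\max(t,0)$ and $t_-=\max(-t,0)$. Let $\mathcal K$ be the closed convex cone of monotone real functions.

We use standard facts about the nearest-point projection $P_C$ onto a closed convex set $C$. It is 1-Lipschitz, and $\langle u-P_Cu,\ z-P_Cu\rangle\le0$ for all $z\in C$. The function $\operatorname{dist}(\cdot,C)^2$ is convex and differentiable, with gradient $2(u-P_Cu)$ at $u$.

### 2.1 The weighted augmented hypergrid

Let $n\ge2$. An *edge* is a pair $e=(x,y)$ in which $y$ is obtained by increasing one coordinate of $x$ by some $\ell\ge1$. Its weight is $w_e=1/(\ell+1)$.

Let $H_j=\sum_{i\le j}1/i$ and $W=H_n$. In any one coordinate, the edges leaving a point have total weight at most $W$, and so do the edges entering it. Define
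$$\nabla g(e)=g(y)-g(x),\qquad\quad \langle u,u'\rangle=n^{-d}\sum_e w_e\,u(e)u'(e)$$
for functions $g$ on points and $u,u'$ on edges.

**Lemma 4 (directed Poincaré inequality).** Every $g:[n]^d\to\mathbb R$ satisfies $\operatorname{dist}(g,\mathcal K)^2\le2\|(\nabla g)_-\|^2$.

*Proof.* **One dimension.** For $p\le q$, put $v(p,q)=v(q,p)=(g(p)-g(q))_+$. Define $r\ge0$ by
$$r(p)^2=\sum_{j\in[n]}\frac{v(p,j)^2}{|p-j|+1}.$$
Then $\|r\|^2=2\|(\nabla g)_-\|^2$.

For $p\le j\le q$ we have $g(p)-g(q)\le v(p,j)+v(j,q)$. Averaging over these $q-p+1$ values of $j$ and applying Cauchy–Schwarz gives $g(p)-g(q)\le r(p)+r(q)$. Hence the monotone function $h(q)=\max_{p\le q}(g(p)-r(p))$ satisfies $|h-g|\le r$. This proves the case $d=1$.

**Tensorization.** Let $\mathcal K_i$ be the cone of functions that are nondecreasing in coordinate $i$. By the case $d=1$, applied on every axis-parallel line, it suffices to prove
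$$\operatorname{dist}(g,\mathcal K)^2\le\sum_i\operatorname{dist}(g,\mathcal K_i)^2.\tag{3}$$

First, the projection $P$ onto monotone functions on $[n]$ preserves pointwise order. To see this, let $u\le u'$, and put $h=Pu$, $h'=Pu'$ and $k=(h-h')_+$. Both $h-k=\min(h,h')$ and $h'+k=\max(h,h')$ are monotone. Thus $\langle u-h,-k\rangle\le0$ and $\langle u'-h',k\rangle\le0$. Adding gives $\|k\|^2\le\langle u-u',k\rangle\le0$, so $h\le h'$.

The projection $P_i$ onto $\mathcal K_i$ applies $P$ to each line in direction $i$. It therefore maps each $\mathcal K_j$ into itself. So for any $h$ on $[n]^d$,
$$\operatorname{dist}(P_ih,\mathcal K_j)\le\|P_ih-P_iP_jh\|\le\operatorname{dist}(h,\mathcal K_j).$$
Put $q_i=h-P_ih$. By convexity,
$$0\ge\operatorname{dist}(h-q_i,\mathcal K_j)^2-\operatorname{dist}(h,\mathcal K_j)^2\ge-2\langle q_j,q_i\rangle .$$
Hence $\|\sum_iq_i\|^2\ge\sum_i\|q_i\|^2$.

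Let $F(h)=(\sum_i\operatorname{dist}(h,\mathcal K_i)^2)^{1/2}$. Wherever $F>0$, its gradient is $\sum_iq_i/F(h)$, which has norm at least $1$.

Fix $0<\lambda<1$, and let $h$ minimize the continuous coercive function $F(h)+\lambda\|h-g\|$. If $F(h)>0$, a small step against the gradient of $F$ would decrease this objective. So $F(h)=0$, which means $h\in\mathcal K$. Comparing with the objective at $g$ gives $\lambda\|h-g\|\le F(g)$. Letting $\lambda\to1$ proves (3). ∎

On the line $[n]$, the weight entering $j$ minus the weight leaving $j$ is
$$\phi(j)=H_j-H_{n+1-j}.$$

**Lemma 5 (influence).** We have $\mathbb E\phi=0$ and $\mathbb E\phi^2\le4$. Every monotone Boolean $g$ on $[n]^d$ satisfies $\|\nabla g\|^2\le\sqrt d$.

*Proof.* Let $\alpha(j)=H_n-H_j\in[0,\ln(n/j)]$. Then $\phi(j)=\alpha(n+1-j)-\alpha(j)$. So $\mathbb E\phi=0$ and $\mathbb E\phi^2\le2\mathbb E\alpha^2\le2\int_0^1\ln^2t\,dt=4$.

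For monotone Boolean $g$, the gradient takes values in $\{0,1\}$. Hence
$$\|\nabla g\|^2=n^{-d}\sum_ew_e\nabla g(e)=\mathbb E\Big[\big(g(x)-\tfrac12\big)\sum_i\phi(x_i)\Big]\le\tfrac12\sqrt{4d}.\qquad∎$$

### 2.2 Domain reduction

We estimate a slightly more general quantity than $\varepsilon_f$. For $[0,1]$-valued functions $a,b$ on a grid, let
$$\operatorname{cost}(g)=\mathbb E[a(1-g)+bg],\qquad\operatorname{opt}(a,b)=\min\{\operatorname{cost}(g):g\text{ monotone},\ 0\le g\le1\}.$$
Since $g=\int_0^1\mathbf 1[g>t]\,dt$, the minimum is attained by a Boolean function. In particular, $\varepsilon_f=\operatorname{opt}(f,1-f)$.

**Lemma 6.** Let $\Omega=[n_1]\times\dots\times[n_d]$ and $m\ge d$. For $i\in[d]$ and $j\in[m]$, let $U_{i,j}$ be independent and uniform in $(\frac{j-1}m,\frac jm]$. Define the order-preserving map $\pi:[m]^d\to\Omega$ by $\pi(z)_i=\lceil n_iU_{i,z_i}\rceil$. Then for all $a,b:\Omega\to[0,1]$,
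$$\mathbb E_\pi\big|\operatorname{opt}(a\circ\pi,b\circ\pi)-\operatorname{opt}(a,b)\big|\le3\sqrt{d/m}.$$

*Proof.* Regard functions on $\Omega$ as step functions on $(0,1]^d$, through $u\mapsto(\lceil n_iu_i\rceil)_i$. Cut $(0,1]^d$ into $m^d$ cubic blocks, and let $\bar a,\bar b:[m]^d\to[0,1]$ be the block averages of $a,b$. Partition $[m]^d$ into *diagonals*, meaning maximal progressions with difference $(1,\dots,1)$. There are at most $dm^{d-1}$ diagonals.

We first show that
$$\operatorname{opt}(a,b)\le\operatorname{opt}(\bar a,\bar b)\le\operatorname{opt}(a,b)+d/m.$$
For the left inequality, take a monotone function that is constant on blocks and average it over the cells of $\Omega$. This preserves monotonicity and cost.

For the right inequality, take an optimal Boolean $g$ on $\Omega$. Every point of a block lies below every point of the later blocks on its diagonal. So $g$ is non-constant on at most one block per diagonal. Replacing $g$ by its maximum on each block preserves monotonicity and changes the cost by at most $d/m$.

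Next we compare $(a\circ\pi,b\circ\pi)$ with $(\bar a,\bar b)$. Along a diagonal, the variables $a(\pi(z))-\bar a(z)$ are independent, because they use disjoint sets of the $U_{i,j}$. They have mean zero and variance at most $1/4$. The same holds for $b$.

A monotone Boolean function is a threshold on each diagonal. So a diagonal's contribution to the difference of its two costs is $m^{-d}$ times a prefix sum of the $a$-variables plus a suffix sum of the $b$-variables. On a diagonal of length $\ell$, Doob's $L^2$ inequality bounds the expected maximum absolute value of each kind of sum by $\sqrt\ell$. By Cauchy–Schwarz,
$$\mathbb E\big|\operatorname{opt}(a\circ\pi,b\circ\pi)-\operatorname{opt}(\bar a,\bar b)\big|\le2m^{-d}\sum_{\text{diagonals}}\sqrt\ell\le2\sqrt{d/m}.$$
Since $d/m\le\sqrt{d/m}$, the lemma follows. ∎

## 3. Estimating the distance

Theorem 1 is the case $(a,b)=(f,1-f)$ of the following result.

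**Theorem 7.** Let $\theta,\eta\in(0,1]$ and $a,b:[n_1]\times\dots\times[n_d]\to[0,1]$. With the number of non-adaptive queries in (2), one can output a number that lies in $[(1-\theta)\operatorname{opt}(a,b)-\eta,\ \operatorname{opt}(a,b)+\eta]$ with probability at least $0.7$.

First apply Lemma 6 with $m=\lceil120^2d/\eta^2\rceil$. By Markov's inequality, the optimum changes by at most $\eta/4$ with probability at least $0.9$. For the rest of this section, $a,b$ denote the reduced functions on $[n]^d$ with $n=m$, and $\Delta$ is their optimum.

### 3.1 The linear program

Let $\mathcal I$ be the disjoint union of the points and the edges. Give it the measure $\nu(x)=n^{-d}$, $\nu(e)=w_en^{-d}$. An element of $\mathcal H=L^2(\nu)$ is a pair $v=(g,u)$, with $\|v\|^2=\|g\|^2+\|u\|^2$. Define a subspace and a box:
$$\mathcal G=\{(g,\nabla g):g:[n]^d\to\mathbb R\},\qquad\mathcal C=\{(g,u):0\le g\le1,\ u\ge0\}.$$
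Put $c=(a-b,0)$, so that $\|c\|\le1$. For $v=(g,u)$, set
$$\operatorname{cost}(v)=\operatorname{cost}(g)=\mathbb Ea-\langle c,v\rangle.$$
Then $\Delta$ is the minimum cost on $\mathcal G\cap\mathcal C$. By Lemma 5, a Boolean minimizer gives a point $z^*\in\mathcal G\cap\mathcal C$ with
$$\operatorname{cost}(z^*)=\Delta,\qquad\|z^*\|^2\le1+\sqrt d\le2\sqrt d.\tag{4}$$

**Lemma 8 (repair).** If $v\in\mathcal C$ and $0<\gamma<1/2$, then
$$(1-2\gamma)\Delta\le\operatorname{cost}(v)+\operatorname{dist}(v,\mathcal G)^2/\gamma.$$

*Proof.* Write $v=(g,u)$. Let $(g',\nabla g')$ be the nearest point of $\mathcal G$, at distance $\rho$. Since $u\ge0$, we have $(\nabla g')_-\le|u-\nabla g'|$. By Lemma 4 there is $h\in\mathcal K$ with
$$\|g-h\|\le\|g-g'\|+\sqrt2\,\|u-\nabla g'\|\le\sqrt3\,\rho.$$
Let $h'$ be $(h-\gamma)/(1-2\gamma)$, clipped to $[0,1]$. It is monotone, and pointwise
$$(1-2\gamma)h'\le(h-\gamma)_+\le g+(h-g-\gamma)_+,$$
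$$(1-2\gamma)(1-h')\le(1-\gamma-h)_+\le(1-g)+(g-h-\gamma)_+.$$
Multiply these by $b$ and $a$ respectively, add, and average. Using $(t-\gamma)_+\le t^2/(4\gamma)$, we get
$$(1-2\gamma)\operatorname{cost}(h')\le\operatorname{cost}(g)+\mathbb E(|g-h|-\gamma)_+\le\operatorname{cost}(v)+\frac{3\rho^2}{4\gamma}.$$
Finally, $\operatorname{cost}(h')\ge\Delta$. ∎

### 3.2 Solving it in few iterations

Let $\Pi$ be the orthogonal projection onto $\mathcal G$, and let $R=2\Pi-I$. This is a self-adjoint isometry that does not depend on $a$ or $b$. For a step size $\tau>0$ and an integer $T\ge1$, define
$$s_0=0,\qquad v_k=P_{\mathcal C}(s_k+\tau c),\qquad s_{k+1}=R(2v_k-s_k),\qquad\bar v=\frac1T\sum_{k=0}^{T-1}v_k.\tag{5}$$
The projection $P_{\mathcal C}$ clips each coordinate separately, and $\bar v\in\mathcal C$.

**Lemma 9.** $\displaystyle\operatorname{cost}(\bar v)+\frac T\tau\operatorname{dist}(\bar v,\mathcal G)^2\le\Delta+\frac{\sqrt d}{2T\tau}.$

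*Proof.* Put $p_k=s_k-v_k$. Since $z^*\in\mathcal C$, the projection inequality gives $\langle p_k+\tau c,\ z^*-v_k\rangle\le0$. That is,
$$\langle p_k,v_k-z^*\rangle\ge\tau(\operatorname{cost}(v_k)-\Delta).$$
Let $q\in\mathcal G^\perp$. Then $R(z^*-q)=z^*+q$ and $s_{k+1}=R(v_k-p_k)$. Therefore
$$\begin{aligned}\|s_k-z^*-q\|^2-\|s_{k+1}-z^*-q\|^2&=\|(v_k-z^*)+(p_k-q)\|^2-\|(v_k-z^*)-(p_k-q)\|^2\\&=4\langle v_k-z^*,\ p_k-q\rangle\\&\ge4\tau(\operatorname{cost}(v_k)-\Delta)-4\langle v_k,q\rangle.\end{aligned}$$
Summing over $k<T$ gives
$$4T\tau(\operatorname{cost}(\bar v)-\Delta)-4T\langle\bar v,q\rangle\le\|z^*\|^2+\|q\|^2.$$
Take $q=-2T(\bar v-\Pi\bar v)$. Then $-4T\langle\bar v,q\rangle-\|q\|^2=4T^2\operatorname{dist}(\bar v,\mathcal G)^2$. Now use (4) and divide by $4T\tau$. ∎

Choose
$$T=\left\lceil\frac{4d^{1/4}}{\sqrt{\theta\eta}}\right\rceil,\qquad\gamma=\frac\theta4,\qquad\tau=\frac{\gamma T}2.$$
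With $\rho=\operatorname{dist}(\bar v,\mathcal G)$, Lemmas 9 and 8 give
$$\operatorname{cost}(\bar v)+2\rho^2/\gamma\le\Delta+\eta/4,\qquad2\operatorname{cost}(\bar v)+2\rho^2/\gamma\ge(2-\theta)\Delta.$$
The first inequality, and the difference of the two, yield
$$(1-\theta)\Delta-\eta/4\le\operatorname{cost}(\bar v)\le\Delta+\eta/4.\tag{6}$$

### 3.3 Making each iteration sparse

**Lemma 10.** Let $A=13dW$. For every integer $M\ge1$ there is a random matrix $\tilde R$, whose law does not depend on $a,b$, with at most $M$ nonzero entries per row, such that for every fixed $z\in\mathcal H$,
$$\mathbb E\,\tilde Rz=Rz,\qquad\mathbb E\|(\tilde R-R)z\|^2\le\frac{A^2}M\|z\|^2.$$

*Proof.* Write $(Rz)(i)=\sum_{j\in\mathcal I}R_{ij}z(j)$. We first bound the row sums $A_i=\sum_j|R_{ij}|$.

Let $Bg=(g,\nabla g)$, so that $\Pi=B(B^*B)^{-1}B^*$. We have
$$B^*(g,u)(x)=g(x)+\sum_{e\text{ entering }x}w_eu(e)-\sum_{e\text{ leaving }x}w_eu(e),$$
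$$B^*Bg(x)=g(x)+\sum_{y\text{ adjacent to }x}w_{xy}\,(g(x)-g(y)).$$
In the supremum norm, $B$ has norm at most $2$ and $B^*$ has norm at most $1+2dW$. Evaluating $B^*Bg$ at a point where $|g|$ is largest shows that $\|B^*Bg\|_\infty\ge\|g\|_\infty$. So $(B^*B)^{-1}$ has norm at most $1$. Hence
$$A_i\le4(1+2dW)+1\le A.$$
Also $A_i>0$, since $R$ is invertible.

For each $i$, draw independent indices $J_1,\dots,J_M$ with $\Pr[J_l=j]=|R_{ij}|/A_i$, and set
$$(\tilde Rz)(i)=\frac{A_i}M\sum_{l=1}^M\operatorname{sgn}(R_{iJ_l})\,z(J_l).$$
This has mean $(Rz)(i)$ and variance at most $\frac AM\sum_j|R_{ij}|z(j)^2$. Self-adjointness means that $\nu(i)R_{ij}=\nu(j)R_{ji}$. So
$$\mathbb E\|(\tilde R-R)z\|^2\le\frac AM\sum_j\nu(j)z(j)^2\sum_i|R_{ji}|\le\frac{A^2}M\|z\|^2.\qquad∎$$

### 3.4 The algorithm and the proof of Theorem 7

Put $\zeta=\eta/40$ and $M=\lceil10A^2T^3/\zeta^2\rceil$. Define $\tilde s_k,\tilde v_k$ by (5), using an independent copy $\tilde R_k$ of $\tilde R$ in place of $R$ at step $k$. Let $\tilde g:[n]^d\to[0,1]$ be the first component of $\frac1T\sum_{k<T}\tilde v_k$.

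The algorithm samples $O(\eta^{-2})$ uniform points $x$ and computes $\tilde g(x)$ at each by unrolling the recursion. It outputs the sample mean of $a(1-\tilde g)+b\tilde g$.

**Queries.** One coordinate of $\tilde s_{k+1}$ is determined by at most $M$ coordinates of $\tilde s_k$ and the same coordinates of $c$. The matrix $\tilde R_k$ alone specifies these coordinates. By induction, one coordinate of $\tilde v_k$ is determined by at most $(M+1)^k$ coordinates of $c$, at locations that do not depend on $a,b$.

So the algorithm is non-adaptive and makes $O(\eta^{-2}T(M+1)^T)$ queries. Since $M\le(2d/(\theta\eta))^{O(1)}$, this is the bound (2).

**Accuracy.** Let $\Gamma(s)=2P_{\mathcal C}(s+\tau c)-s$. In each coordinate, $\Gamma$ is continuous and piecewise linear with slopes $\pm1$. So it is 1-Lipschitz on $\mathcal H$. Also $\|\Gamma(0)\|\le2$, because $\Gamma(0)$ vanishes on edges and takes values in $[0,2]$ on points. Since $s_{k+1}=R\Gamma(s_k)$, induction gives
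$$\|\Gamma(s_k)\|\le2(k+1)\le2T\qquad(k<T).$$

Let $e_k=\mathbb E\|\tilde s_k-s_k\|^2$. We have
$$\tilde s_{k+1}-s_{k+1}=R\big(\Gamma(\tilde s_k)-\Gamma(s_k)\big)+(\tilde R_k-R)\Gamma(\tilde s_k).$$
Given $\tilde s_k$, the first term is fixed and the second has mean zero. So Lemma 10 gives
$$e_{k+1}\le e_k+\frac{A^2}M\,(2e_k+8T^2).$$
While $e_k\le1$, the increment is at most $10A^2T^2/M\le\zeta^2/T$. Hence $e_k\le\zeta^2$ for all $k\le T$.

Since $P_{\mathcal C}$ is 1-Lipschitz and $\|c\|\le1$, it follows that $\mathbb E|\operatorname{cost}(\tilde g)-\operatorname{cost}(\bar v)|\le\zeta$. So this error is at most $\eta/4$ with probability at least $0.9$. By Chebyshev's inequality, the final sampling error is also at most $\eta/4$ with probability at least $0.9$. Combining these two errors with (6) and the domain reduction proves Theorem 7. ∎

## 4. Proof of Theorem 2

**Unateness.** For $o\in\{\pm1\}^d$, let $\varepsilon_{f,o}$ be the distance of $f$ to monotonicity in the order that reverses each coordinate $i$ with $o_i=-1$. To estimate it, change only the box $\mathcal C$: require $o_iu(e)\ge0$ for the edges $e$ in direction $i$.

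The edge weights and the law of $\pi$ are invariant under reflecting coordinates. So Lemmas 4–6 hold for the new order, and the analysis of Section 3 applies unchanged.

The queries depend only on $\pi$, the matrices $\tilde R_k$ and the final sample. Therefore the same queries serve all $2^d$ orientations. Run the algorithm $O(d)$ times independently, and take the median estimate for each $o$. By a Chernoff bound and a union bound, all $2^d$ medians lie in their target intervals with probability at least $2/3$. Output the smallest median. It estimates $\min_o\varepsilon_{f,o}$, the distance to unateness, as required.

**Intersecting families.** Let $\bar x$ denote the complement of $x$. Set $a(x)=f(x)$ and $b(x)=f(\bar x)$.

If $f$ is intersecting, the indicator of the upward closure of $f^{-1}(1)$ has cost $0$. Conversely, for any monotone Boolean $g$, the family
$$\{x:f(x)=1,\ g(x)=1,\ g(\bar x)=0\}$$
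is intersecting. Indeed, if $x\le\bar y$ for two of its members, then $1=g(x)\le g(\bar y)=0$. This family differs from $f^{-1}(1)$ on a set of measure at most $\operatorname{cost}(g)$.

So $\operatorname{opt}(a,b)=0$ if $f$ is intersecting, and $\operatorname{opt}(a,b)\ge\varepsilon$ if $f$ is $\varepsilon$-far from intersecting. Apply Theorem 7 with $\theta=1/4$ and $\eta=\varepsilon/4$.

**$k$-monotonicity.** A function $h$ is $k$-monotone exactly when $h=\ell\bmod2$ for some monotone $\ell:[n]^d\to\{0,\dots,k\}$. The "if" direction is immediate. For "only if", let $\ell(x)$ be the length of the longest chain of points $\le x$ with values $1,0,1,\dots$.

Equivalently, $h=\sum_{j=1}^k(-1)^{j+1}g_j$ for monotone Boolean functions $g_1\ge\dots\ge g_k$. Such tuples correspond to monotone Boolean functions $G$ on $[n]^d\times[k]$, through $G(x,k+1-j)=g_j(x)$.

Define $F(x,k+1-j)$ to be $f(x)$ for odd $j$ and $1-f(x)$ for even $j$. Then
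$$\Pr[f\ne h]-\mathbb Ef=\sum_j(-1)^{j+1}\mathbb E[(1-2f)g_j]=k\big(\Pr[F\ne G]-\mathbb EF\big).$$
So the distance of $f$ to $k$-monotonicity is $k\varepsilon_F+\mathbb Ef-k\,\mathbb EF$. Estimate $\varepsilon_F$ by Theorem 7, with both accuracy parameters equal to $\eta/(4k)$, and estimate the two means by sampling. ∎

## 5. The one-sided tester

### 5.1 The test

Let $n\ge2$ and $0<\varepsilon\le1/2$. (No function is more than $1/2$-far from monotone.) Put
$$\delta=\frac{\varepsilon}{100\sqrt{dW}},\qquad\Lambda=20\ln(1/\delta),$$
and let $\Sigma$ be the set of powers of two in $[\delta/8,1]$.

Define a random upward path from a point $x$ as follows. Independently for each coordinate $i$, choose a clock $\kappa_i$ uniformly in $[0,1]$, and independently choose a target $Y_i$ with
$$\Pr[Y_i=x_i+\ell]=\frac1{(\ell+1)W}\qquad(1\le\ell\le n-x_i).$$
With the remaining probability, $Y_i=x_i$. Set $X(t)_i=Y_i$ if $\kappa_i\le t$, and $X(t)_i=x_i$ otherwise.

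**The test.** Choose $x\in[n]^d$, $t\in[\delta,2\delta]$ and $\sigma\in\Sigma$ uniformly and independently, and draw a path from $x$. Query the chain
$$x\le X(t-\sigma\delta)\le X(t),$$
and reject if $f$ is not monotone on it.

**Proposition 11.** If $\varepsilon_f\ge\varepsilon$, the test rejects with probability $p=\Omega\big(\varepsilon\delta/(W\Lambda^3)\big)$.

*Proof of Theorem 3 from Proposition 11.* Apply Lemma 6 with $m=\lceil60^2d/\varepsilon^2\rceil$. If $f$ is monotone, so is $f\circ\pi$. If $\varepsilon_f\ge\varepsilon$, then $\varepsilon_{f\circ\pi}\ge\varepsilon/2$ with probability at least $0.9$.

Run the test on $f\circ\pi$ with parameter $\varepsilon/2$. Both $W$ and $\Lambda$ are now $O(\log(2d/\varepsilon))$. So $O(\varepsilon^{-2}\sqrt d\,W^{3/2}\Lambda^3)$ repetitions suffice, which is the claimed bound. ∎

It remains to prove the proposition. We may assume $p\le\varepsilon/100$. Define
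$$G(x)=\mathbb E\big[f(X(t))\mid x\big],$$
where the expectation is over both the path and $t$.

### 5.2 The function $G$ has a large negative gradient

As in the persistence argument of [KMS18], we first show that the path seldom changes the value of $f$.

For fixed $t$ and uniform $x$, the point $X(t)$ has density $\varrho(y)=\prod_i(1+t\phi(y_i)/W)$ with respect to the uniform measure. By Lemma 5 and $t\le2\delta$,
$$\|\varrho-1\|^2\le(1+16\delta^2)^d-1\le32\delta^2d.$$
Thus $\mathbb E[f(X(t))-f(x)]=\langle f-\frac12,\varrho-1\rangle\le3\delta\sqrt d$. Averaging over $t$, and using $\Pr[f(x)>f(X(t))]\le p$, we get
$$\|G-f\|^2\le\mathbb E|f(X(t))-f(x)|\le3\delta\sqrt d+2p\le\varepsilon/16.$$

Rounding a monotone real function at $1/2$ shows that $\operatorname{dist}(f,\mathcal K)\ge\sqrt\varepsilon/2$. So $\operatorname{dist}(G,\mathcal K)\ge\sqrt\varepsilon/4$, and Lemma 4 gives
$$\|(\nabla G)_-\|^2\ge\varepsilon/32.\tag{7}$$

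Let $\mathcal B$ be the set of powers of two in $[8\delta,1]$. For $\beta\in\mathcal B$, let $S_\beta(x)$ be the set of edges $e$ leaving $x$ with $\nabla G(e)\le-\beta$. Put
$$q_\beta(x)=\beta^2\,\frac\delta W\sum_{e\in S_\beta(x)}w_e.$$
Edges with $(\nabla G)_-<16\delta$ contribute at most $256\delta^2dW\le\varepsilon/64$ to the left side of (7). Every other edge satisfies $\beta\le(\nabla G)_-<2\beta$ for some $\beta\in\mathcal B$. Hence
$$\sum_{\beta\in\mathcal B}\mathbb E_x\,q_\beta(x)\ge\frac{\varepsilon\delta}{256W}.\tag{8}$$

### 5.3 A negative gradient forces violations

Let $r_\sigma(x)=\Pr[f(X(t-\sigma\delta))>f(X(t))\mid x,\sigma]$.

**Lemma 12.** If $\beta\in\mathcal B$ and $q_\beta(x)\ge\delta^4$, then $r_\sigma(x)\ge q_\beta(x)/(3200\Lambda)$ for some $\sigma\in\Sigma$.

*Proof.* Fix $x$ and $\beta$. Write $S=S_\beta(x)$, $\mu=\frac\delta W\sum_{e\in S}w_e$ and $q=q_\beta(x)=\beta^2\mu$. For a value $\sigma\in\Sigma$ to be chosen, put
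$$D=f(X(t))-f(X(t-\sigma\delta)),\qquad r=r_\sigma(x)=\Pr[D=-1].$$
The laws of $t$ and $t-\sigma\delta$ are at total variation distance $\sigma$, and $t$ is independent of the path. So
$$\mathbb ED\le\sigma,\qquad\Pr[D\ne0]=\mathbb ED+2r\le\sigma+2r.\tag{9}$$

For an edge $e=(x,y)\in S$ in direction $i$, let $\xi_e$ be the event that $Y_i=y_i$ and $t-\sigma\delta<\kappa_i\le t$. For every value of $t$, this event has probability $\sigma\delta w_e/W$. So conditioning on $\xi_e$ does not change the joint law of $t$ and the other coordinates of the path.

On $\xi_e$, coordinate $i$ equals $x_i$ at time $t-\sigma\delta$ and equals $y_i$ at time $t$. On an unconditioned path, from either $x$ or $y$, coordinate $i$ moves by time $2\delta$ with probability at most $2\delta$. Therefore
$$\big|\mathbb E[f(X(t))\mid\xi_e]-G(y)\big|\le2\delta,\qquad\big|\mathbb E[f(X(t-\sigma\delta))\mid\xi_e]-\mathbb Ef(X(t-\sigma\delta))\big|\le2\delta.$$
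Since $\mathbb Ef(X(t))=G(x)$ and $\beta\ge8\delta$, it follows that
$$\mathbb E[D\mid\xi_e]-\mathbb ED\le\nabla G(e)+4\delta\le-\beta/2.$$

Let $N$ count the events $\xi_e$, $e\in S$, that occur. Its mean is $\bar N=\sigma\mu$. Multiplying the last inequality by $\Pr[\xi_e]$ and summing over $e\in S$ gives
$$\mathbb E[D(N-\bar N)]\le-\beta\bar N/2.\tag{10}$$

Events $\xi_e$ in the same direction are disjoint. So, given $t$, the count $N$ is a sum of $d$ independent Bernoulli variables with total mean $\bar N$. Put $\lambda=\sqrt{2\bar N\Lambda}+\Lambda$. Bernstein's inequality gives $\Pr[|N-\bar N|>\lambda]\le2e^{-\Lambda}$. Since $|N-\bar N|\le d$ and $2d\le\delta^{-2}$, every event $Z$ satisfies
$$\mathbb E\big[\mathbf 1_Z\,|N-\bar N|\big]\le\lambda\Pr[Z]+\delta^{18}.\tag{11}$$

**Case 1: $\beta\mu\le60\Lambda$.** Take $\sigma=\beta/4\in\Sigma$. Then $\bar N\le15\Lambda$ and $\lambda\le7\Lambda$. By (9) and (10),
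$$\mathbb E[DN]\le\sigma\bar N-\beta\bar N/2=-q/16.$$
Since $N\ge0$, inequality (11) gives
$$q/16\le\mathbb E[N\mathbf 1_{D=-1}]\le(\bar N+\lambda)r+\delta^{18}\le22\Lambda r+q/32.$$
So $r\ge q/(704\Lambda)$.

**Case 2: $\beta\mu>60\Lambda$.** Let $\sigma$ be the largest power of two that is at most $\min\{1,\ q/(1600\Lambda)\}$. Then either $\sigma=1$, or
$$\sigma>\frac q{3200\Lambda}>\frac{60\beta}{3200}>\frac\delta8.$$
In both cases $\sigma\in\Sigma$. In both cases we also have $\bar N\ge\Lambda$: in the first, $\bar N=\mu>60\Lambda$, and in the second, $\bar N>(\beta\mu)^2/(3200\Lambda)>\Lambda$.

Hence $\lambda\le\frac52\sqrt{\bar N\Lambda}$ and $\delta^{18}\le\beta\bar N/4$. Combining (10), (11) with $Z=\{D\ne0\}$, and (9) gives $\beta\bar N/4\le\lambda(\sigma+2r)$. So
$$\sigma+2r\ge\frac\beta{10}\sqrt{\frac{\bar N}\Lambda}=\frac1{10}\sqrt{\frac{\sigma q}\Lambda}\ge4\sigma.$$
Thus $r\ge3\sigma/2$. This rules out $\sigma=1$, so $r>q/(3200\Lambda)$. ∎

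*Proof of Proposition 11.* By Lemma 12, every $x$ satisfies
$$\max_{\sigma\in\Sigma}r_\sigma(x)\ge\frac1{3200\Lambda|\mathcal B|}\sum_{\beta\in\mathcal B}\big(q_\beta(x)-\delta^4\big).$$
We have $|\mathcal B|\delta^4\le\delta^3\le\varepsilon\delta/(10^4W)$, and both $|\Sigma|$ and $|\mathcal B|$ are $O(\Lambda)$. Averaging over $x$ and using (8),
$$p\ge\frac1{|\Sigma|}\,\mathbb E_x\max_{\sigma\in\Sigma}r_\sigma(x)=\Omega\Big(\frac{\varepsilon\delta}{W\Lambda^3}\Big).\qquad∎$$
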